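\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\PSL}{\operatorname{PSL}(2,\mathbb R)}
\newcommand{\PSLC}{\operatorname{PSL}(2,\mathbb C)}
\newcommand{\D}{\mathbb D}
\newcommand{\HH}{\mathbb H^3}
\newcommand{\Chat}{\widehat{\mathbb C}}
\newcommand{\E}{\mathbb E}
\newcommand{\cF}{\mathcal F}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\sys}{\operatorname{sys}}
\newcommand{\lf}{\ell_{\mathit{flat}}}

\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}
\newtheorem*{NNTheorem}{Theorem}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}{Corollary}
\newtheorem{Problem}{Problem}
\theoremstyle{remark}
\newtheorem*{NNRemark}{Remark}
\newtheorem*{NNExample}{Example}

\begin{document}

\title[Lyapunov exponents of Cannon--Thurston maps]
{Lyapunov exponents of Cannon--Thurston maps along Teichm\"uller geodesics}
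\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Teichm\"uller geodesic flow, Lyapunov exponent, Kleinian surface group, Cannon--Thurston map, Hausdorff dimension}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Flat surfaces and Teichm\"uller discs}

A \textit{flat surface} $S=(X,q)$ consists of a closed Riemann surface $X$ of genus $g\ge2$ and a holomorphic quadratic differential $q$ of area one. Squares of Abelian differentials are allowed. Away from the zeroes, $q=d\zeta^2$ in a flat coordinate $\zeta$. A point where $q$ has order $d\ge0$ has cone angle $(d+2)\pi$; regular points have order $0$. The length of the shortest saddle connection is denoted by $\lf(S)$.

The group $\PSL$ acts on flat surfaces by composition with the flat coordinates. All surfaces in an orbit therefore share the underlying topological surface, the zeroes and the area measure. The subgroup $g_t=\operatorname{diag}(e^t,e^{-t})$ gives the Teichm\"uller geodesic flow. Whenever we make measurable choices, we work with a level three structure, so that the surfaces have no automorphisms.

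For $z$ in the unit disc $\D$ let $S_z$ be the flat surface with the coordinate
\[
\frac{\zeta+z\bar\zeta}{\sqrt{1-|z|^2}}\,,
\]
and let $X_z$ be the underlying Riemann surface. This family is the \textit{Teichm\"uller disc} of $S$. We give $\D$ the metric of curvature $-4$. A point $z$ at distance $t$ from the origin has $|z|=\tanh t$, and $g_tS=S_{\tanh t}$. We write $\omega_z$ for the harmonic measure on $\partial\D$ seen from $z$.

A point $\xi\in\partial\D$ defines the directional foliation $\cF_\xi$ tangent to the kernel of $d\zeta+\xi\,d\bar\zeta$. Thus $\cF_1$ is vertical and $\cF_{-1}$ is horizontal. We call $\xi$ \textit{generic} if $\cF_\xi$ has no saddle connections. All but countably many $\xi$ are generic.

\subsection{The hyperbolic manifold of a Teichm\"uller geodesic}
\label{ss:manifold}

Let $\Gamma=\pi_1(X)$. For $z,w\in\D$ let
\[
\rho(z,w):\Gamma\to\PSLC
\]
be the quasi-Fuchsian representation which uniformizes $X_z$ and the mirror image of $X_w$. It is defined up to conjugacy, and it depends holomorphically on $(z,\bar w)$, see~\cite{AB}. We denote by $\ell_\rho(\gamma)$ the translation length of $\rho(\gamma)$ in $\HH$, and by $\ell_X(\gamma)$ the length of the closed geodesic on $X$ in the metric of curvature $-1$. In particular $\ell_{\rho(z,z)}=\ell_{X_z}$.

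\begin{NNTheorem}[W.~Thurston; J.~Brock, R.~Canary, Y.~Minsky]
Let $\xi\in\partial\D$ be generic, let $\eta\in\overline\D$ be different from $\xi$, and let $(z_n,w_n)\in\D^2$ tend to $(\xi,\eta)$.
\begin{itemize}
\item[(a)] The sequence $\rho(z_n,w_n)$ has a subsequence which converges up to conjugacy.
\item[(b)] If $\eta\in\D$, or if $\eta$ is generic, the whole sequence converges to a discrete faithful representation $\rho(\xi,\eta)$ depending only on $\xi$ and $\eta$. For generic $\eta$ this is the doubly degenerate representation whose ending laminations are given by $\cF_\xi$ and $\cF_\eta$.
\end{itemize}
\end{NNTheorem}

For $\eta\in\D$ part (a) is the compactness theorem of Bers~\cite{Bers}. For $\eta\in\partial\D$ it is the Double Limit Theorem~\cite{Thurston,Otal}; see also the survey~\cite{Lecuire}. Its hypothesis is satisfied for the following reason. Limit points $\mu,\mu'$ of $X_{z_n}$ and $X_{w_n}$ in the Thurston boundary have $i(\mu,\cF_\xi)=i(\mu',\cF_\eta)=0$. So $\mu$ has the same minimal filling support as $\cF_\xi$, while $\mu'$ has a different support because $i(\cF_\xi,\cF_\eta)>0$. Hence $\mu$ and $\mu'$ bind the surface. Part (b) follows from the continuity of ending laminations~\cite{BBCM} and the Ending Lamination Theorem~\cite{BCM}.

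When $1$ and $-1$ are generic we put $\rho_S:=\rho(1,-1)$. This representation depends only on the Teichm\"uller geodesic: $\rho_{g_tS}=\rho_S$.

\subsection{Cannon--Thurston maps}

The universal cover $\tilde S$ with its flat metric is CAT(0) and Gromov hyperbolic, and its boundary is the circle $\partial\Gamma$. By the vertical or horizontal \textit{leaf} through a point of $\tilde S$ we mean the entire leaf, with all its branches if it contains a zero. Suppose that $1$ and $-1$ are generic. In flat terms, the theorems of~\cite{Mj1,Mj2}, which extend~\cite{CT,Minsky}, read as follows.

\begin{NNTheorem}[J.~Cannon, W.~Thurston; Y.~Minsky; M.~Mj]
There is a continuous $\rho_S$-equivariant surjection $c_S:\partial\Gamma\to\Chat$. Its fibers with more than one point are the sets of ends of the vertical leaves and of the horizontal leaves of $\tilde S$. Distinct leaves give distinct fibers.
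\end{NNTheorem}

For $x\in\tilde S$ let $e^+(x)\in\Chat$ be the image under $c_S$ of the ends of the vertical leaf through $x$. Define $e^-(x)$ in the same way from the horizontal leaf. If $x_n\to x$, vertical rays from $x_n$ subconverge to a vertical ray from $x$, so $e^+$ is continuous. It maps every horizontal segment injectively onto an arc in the sphere. The geometry of these arcs is the subject of this paper.

\subsection{The Lyapunov exponent of a point}
\label{ss:exponent}

Fix a point $P\in S$ and a lift, also denoted by $P$. Let $H\subset\tilde S$ be the horizontal leaf through $P$, and let $|x|$ be the distance from $x\in H$ to $P$. Normalize $\rho_S$ so that
\[
e^+(P)=0,\qquad e^-(P)=\infty .
\]
The vertical leaf through $x\in H$ stays at distance at least $|x|$ from $P$. Hence its ends tend to an end of $H$ when $x$ does, and $e^+(x)\to\infty$ as $|x|\to\infty$. Moreover $e^+(x)\ne0,\infty$ for $x\in H\setminus\{P\}$. It follows that the nondecreasing functions
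\[
M(r)=\max_{x\in H,\ |x|\le r}|e^+(x)|,\qquad
m(r)=\min_{x\in H,\ |x|\ge r}|e^+(x)|
\]
satisfy $0<m(r)\le M(r)<\infty$. Passing from $S$ to $g_tS$ replaces them by $M(e^{-t}r)$ and $m(e^{-t}r)$.

Let $\nu$ be a $\PSL$-invariant probability measure on a stratum of flat surfaces. Choose $P$ either uniformly among the zeroes of a given order, or according to the flat area. In both cases we get an invariant probability measure $\hat\nu$ on the space of pairs $(S,P)$.

\begin{Lemma}
\label{lm:existence}
For $\hat\nu$-almost every $(S,P)$ the limit
\begin{equation}
\label{eq:v}
v(S,P)=\lim_{x\in H,\ x\to P}\frac{\log|e^+(x)|}{\log|x|}
=\lim_{r\to0}\frac{\log M(r)}{\log r}\in[0,\infty]
\end{equation}
exists. It is constant on almost every ergodic component of $\hat\nu$.
\end{Lemma}

\begin{proof}
We may assume that $\hat\nu$ is ergodic; then $g_1$ is ergodic by Moore's theorem. The function $\varphi=\log\big(M(1)/M(e^{-1})\big)$ is nonnegative, and its Birkhoff sums are $\log\big(M(1)/M(e^{-n})\big)$. So the second limit exists and equals $\int\varphi\,d\hat\nu$.

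Choose $K$ such that the set $\{M(1)\le K\,m(1)\}$ has positive measure. The visiting times $n_j$ of a typical $g_1$-orbit to this set satisfy $n_{j+1}/n_j\to1$. Since $m$ is monotone, $\log m(r)/\log r$ has the same limit as $\log M(r)/\log r$. Finally, $m(|x|)\le|e^+(x)|\le M(|x|)$.
\end{proof}

We call $v(S,P)$ the \textit{Lyapunov exponent of $P$}. By~\eqref{eq:v} it is the H\"older exponent of $e^+$ at $P$. It is also a speed. In the upper half-space model of $\HH$, the point
\begin{equation}
\label{eq:o}
o(S,P):=(0,M(1))
\end{equation}
is attached canonically to $(S,P)$. The point $o(g_tS,P)$ runs along the geodesic from $e^-(P)$ to $e^+(P)$ with asymptotic speed $v(S,P)$. So $v$ is the hyperbolic length, per unit of Teichm\"uller time, of the flow line $\{P\}\times\mathbb R$ pulled tight in the manifold $\HH/\rho_S(\Gamma)\cong X\times\mathbb R$.

\begin{NNExample}
Let $S$ lie on the axis of a pseudo-Anosov map with stretch factor $\lambda$, and let $P$ be a fixed point. The closed orbit of $P$ is homotopic to a closed geodesic of the hyperbolic mapping torus. If $l$ is its length, then $M(\lambda r)=e^lM(r)$, and $v(S,P)=l/\log\lambda$.
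\end{NNExample}

\section{Values of the exponents for invariant measures}

\subsection{Historical remarks}

Lyapunov exponents can rarely be evaluated. M.~Kontsevich~\cite{Kontsevich} and G.~Forni~\cite{Forni} expressed the sum of the positive exponents of the Hodge bundle by averaging over circles in Teichm\"uller discs. A.~Eskin, M.~Kontsevich and A.~Zorich~\cite{EKZ} turned this expression into an explicit formula. The individual exponents of the Hodge bundle remain unknown in general, and we do not determine them. We pass instead from the cohomology of the surface to its Kleinian groups, and there each exponent $v(S,P)$ can be found exactly.

The known comparisons between a Teichm\"uller geodesic and its hyperbolic manifold are coarse. For geodesics in the thick part of the moduli space, Y.~Minsky~\cite{Minsky} obtained a quasi-isometric model, with constants depending on the genus and on the thickness. Typical geodesics do not stay in the thick part, and K.~Rafi~\cite{Rafi} showed that in general the geodesic and the manifold need not have the same short curves. G.~Viaggi~\cite{Viaggi} proved a law of large numbers for volumes of random $3$-manifolds, with a constant which is not explicit.

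The results closest to ours concern one end only. H.~Shiga~\cite{Shiga} applied Fatou's theorem to holomorphic discs in a Bers slice. H.~Miyachi~\cite{Miyachi1,Miyachi2} proved a Poisson formula for bounded pluriharmonic functions on Teichm\"uller space. B.~Deroin and R.~Dujardin~\cite{DD} showed that the Lyapunov exponent of the holonomy along Brownian paths on a fixed surface is constant on its Bers slice.

Three further ideas that we use come from elsewhere. Harmonicity of the logarithm of a derivative is the source of N.~Makarov's theorem~\cite{Makarov} that harmonic measure of a simply connected domain has dimension one. Harmonic dependence of the inverse dimension of a measure on a holomorphic parameter is used in~\cite{Ransford,Astala}. Averaging over a finite set of isometries, almost all of which are in general position with respect to any given direction, is a standard device for random walks; see~\cite{Gouezel}.

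\subsection{Exponents at regular points and at zeroes}

\begin{Theorem}
\label{th:main}
Let $\nu$ be any $\PSL$-invariant probability measure on any stratum of holomorphic quadratic differentials in genus $g\ge2$. For $\nu$-almost every flat surface $S$ the following holds.
\begin{itemize}
\item[(a)] At almost every point $P$ with respect to the flat area,
\[
v(S,P)=1 .
\]
\item[(b)] At every zero $P$ of order $d$,
\[
v(S,P)=\frac{2}{d+2}\,.
\]
\end{itemize}
\end{Theorem}

Theorem~\ref{th:main} is proved at the end of section~\ref{sec:outline}. The answer depends neither on the genus nor on the measure. It is the same for a Teichm\"uller curve and for a whole stratum.

\begin{NNRemark}
At a zero of degree $m$ of an Abelian differential the exponent is $1/(m+1)$. This is the ratio, computed in~\cite[\S3.4]{EKZ}, of the Chern class of the cotangent line at the zero to that of the tautological line. In terms of the exponents $v_j$ of the zeroes, the formula of~\cite{EKZ} for the Hodge bundle of $X$ becomes
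\[
\lambda_1+\dots+\lambda_g=\frac1{12}\sum_j\Big(\frac1{v_j}-v_j\Big)+\frac{\pi^2}{3}\,c_{\mathit{area}} .
\]
Unlike this sum, the exponents $v_j$ receive no contribution from the boundary of the moduli space.
\end{NNRemark}

Part (a) gives an analogue of Makarov's theorem for ending laminations.

\begin{Corollary}
\label{cor:dimension}
For $\nu$-almost every $S$ and for every horizontal segment $I\subset\tilde S$, the image under $e^+$ of the length measure on $I$ is exact dimensional, of dimension one.
\end{Corollary}

\begin{proof}
Near each of its regular points, $I$ crosses a small flat rectangle. All horizontal sections of this rectangle have the same parametrized image under $e^+$. By Theorem~\ref{th:main}(a) and Fubini's theorem, almost every $x\in I$ satisfies
\[
\dist\big(e^+(y),e^+(x)\big)=|y-x|^{1+o(1)}\qquad\text{as }y\to x,\ y\in I .
\]
The map $e^+$ is continuous and injective on $I$. So the preimage in $I$ of the ball of radius $r$ about $e^+(x)$ has length $r^{1+o(1)}$.
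\end{proof}

\subsection{A mean value formula for lengths}

The main tool in the proof is an identity which holds on every Teichm\"uller disc.

\begin{Theorem}
\label{th:mean}
For every flat surface $S$, every $\gamma\in\Gamma$ and all $z,w\in\D$,
\begin{equation}
\label{eq:mean}
\iint\ell_{\rho(\xi,\eta)}(\gamma)\,d\omega_z(\xi)\,d\omega_w(\eta)=\ell_{\rho(z,w)}(\gamma).
\end{equation}
\end{Theorem}

Theorem~\ref{th:mean} is proved in section~\ref{sec:mean}. For $z=w=0$ it says the following. Choose two independent uniform directions on $S$ and use them as ending laminations. Then the expected length of any closed curve in the resulting $3$-manifold equals its hyperbolic length on $X$. In particular, in every genus the former length exceeds $K$ times the latter with probability at most $1/K$.

Denote by $c_{\xi,\eta}$ the Cannon--Thurston map of $\rho(\xi,\eta)$.

\begin{Corollary}
\label{cor:walk}
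Let $\sigma$ be the hitting measure on $\partial\Gamma$ of a random walk whose finite support generates $\Gamma$ as a semigroup. Let $\dim_X\sigma$ be its dimension in the visual metric of the hyperbolic surface $X$. Then for every flat surface $S=(X,q)$,
\[
\iint\frac{d\omega_0(\xi)\,d\omega_0(\eta)}{\dim\,(c_{\xi,\eta})_*\sigma}=\frac1{\dim_X\sigma}\,.
\]
\end{Corollary}

Corollary~\ref{cor:walk} is also proved in section~\ref{sec:mean}.

\subsection{Surfaces of infinite type}

The representations $\rho(z,w)$ are defined by the Beltrami differential $\bar q/|q|$. So they make sense for any hyperbolic Riemann surface and any nonzero holomorphic quadratic differential, integrable or not. The Double Limit Theorem survives in this generality for almost every pair of directions.

\begin{Theorem}
\label{th:infinite}
Let $X$ be a Riemann surface of arbitrary topological type with non-Abelian fundamental group $\Gamma$, and let $q\ne0$ be a holomorphic quadratic differential on $X$. For almost every $(\xi,\eta)\in(\partial\D)^2$ the representations $\rho(s\xi,s\eta)$ converge up to conjugacy, as $s\to1$, to a discrete faithful representation without accidental parabolics. The mean length of any $\gamma\in\Gamma$ in the limit is at most $\ell_X(\gamma)$.
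\end{Theorem}

Theorem~\ref{th:infinite} is proved in section~\ref{sec:infinite}.

Theorem~\ref{th:main} concerns almost every geodesic, and our proof does not reach the closed ones.

\begin{Problem}
Order the pseudo-Anosov conjugacy classes in a stratum by their stretch factor $\lambda$. Is it true for most of them that a zero of order $d$ and period $p$ gives a closed geodesic of length $\big(\frac{2}{d+2}+o(1)\big)\,p\log\lambda$ in the mapping torus?
\end{Problem}

\section{Outline of proofs}
\label{sec:outline}

In this section we derive Theorem~\ref{th:main} from Theorem~\ref{th:mean} and from two propositions, which are proved in sections~\ref{sec:radius} and~\ref{sec:lengths}. The first one computes the length of a flow line across a quasi-Fuchsian manifold, up to a harmonic function. The second one converts distances into lengths of closed curves. Theorem~\ref{th:mean} then carries the computation over to the doubly degenerate manifold.

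From now on $\Gamma=\pi_1(X,P)$, and $d\ge0$ is the order of $P$. We write $|\gamma|_X$ for the hyperbolic length of the geodesic loop at $P$ in the class $\gamma$. For a representation $\rho$ and a point $o\in\HH$ we write $|\gamma|_o=\dist(o,\rho(\gamma)o)$. The letter $C$ denotes absolute constants, which may vary.

\subsection{A flow line in a quasi-Fuchsian manifold}

\begin{Proposition}
\label{pr:radius}
There is a $\hat\nu$-integrable, rotation invariant function $\psi(S,P)$ with the following property. For every $(S,P)$ and every $z\in\D$ one can attach to $\rho(z,0)$ two points $o_-,o_+\in\HH$ such that
\begin{equation}
\label{eq:displacement}
|\gamma|_{o_-}\le C(1+|\gamma|_X),\qquad |\gamma|_{o_+}\le C(1+|\gamma|_{X_z})\qquad\text{for all }\gamma\in\Gamma,
\end{equation}
and
\begin{equation}
\label{eq:distance}
\dist(o_-,o_+)=\frac2{d+2}\log\cosh t+\psi(S,P)-\psi(S_z,P)+U(z).
\end{equation}
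Here $|z|=\tanh t$, and $U$ is a harmonic function on $\D$, depending on $(S,P)$, with $U(0)=0$.
\end{Proposition}

\subsection{Distances and translation lengths}

By an \textit{$N$-frame} we mean a set of $N$ pairwise noncommuting elements of $\Gamma$. For two $N$-frames put
\[
L_\rho(A,A')=\frac1{2N^2}\sum_{\alpha\in A}\sum_{\alpha'\in A'}\ell_\rho(\alpha\alpha').
\]

\begin{Proposition}
\label{pr:lengths}
Let $\rho$ be discrete and faithful, let $A,A'$ be $N$-frames, and let $R\ge1$. Suppose that $|\alpha|_o\le R$ for all $\alpha\in A$ and $|\alpha'|_{o'}\le R$ for all $\alpha'\in A'$. Then
\[
\Big(1-\frac2N\Big)\dist(o,o')-CR\ \le\ L_\rho(A,A')\ \le\ \dist(o,o')+R .
\]
\end{Proposition}

Points with small displacement are supplied by the following inequality~\cite{BF}.

\begin{NNTheorem}[E.~Breuillard, K.~Fujiwara]
For every representation $\rho$ and every finite set $F\subset\Gamma$ there is a point $o\in\HH$ with
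\begin{equation}
\label{eq:BF}
\max_{\gamma\in F}|\gamma|_o\le C+\max_{\gamma\in F\cup F^2}\ell_\rho(\gamma).
\end{equation}
\end{NNTheorem}

We shall need frames of integrable length. Let $\sys X$ be the length of the shortest closed hyperbolic geodesic on $X$.

\begin{Lemma}
\label{lm:frames}
The functions $\log\lf(S)$ and $\log\sys X$ are $\nu$-integrable. For every $N$ there is a measurable choice of an $N$-frame $A(S,P)$ such that the function
$B(S,P)=\max_{\gamma\in A(S,P)}|\gamma|_X$ is $\hat\nu$-integrable.
\end{Lemma}

\begin{proof}
The integrability of $\log\lf$ holds for every invariant probability measure; see~\cite{Veech,EM} and~\cite[\S9.1]{EKZ}. Every essential closed curve has extremal length at least $\lf^2$. For short curves the extremal and hyperbolic lengths are comparable~\cite{Maskit}, so $\log\sys X$ is integrable as well.

By the collar lemma the hyperbolic diameter of $X$ is at most a constant depending on $g$ times $1+|\log\sys X|$. The loops at $P$ of length at most twice the diameter generate $\Gamma$, so two of them, $\alpha$ and $\beta$, do not commute. Take $A=\{\alpha\beta^j:0\le j<N\}$. If $\alpha\beta^i$ commuted with $\alpha\beta^j$ for $i\ne j$, it would commute with $\beta^{j-i}$. Centralizers in $\Gamma$ are cyclic, so it would commute with $\beta$, which is impossible.
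\end{proof}

\subsection{A random walk on the Teichm\"uller disc}

\begin{proof}[Proof of Theorem~\ref{th:main}]
Passing to an ergodic component, we assume that $\hat\nu$ is ergodic and that $\psi$ and $B$ are integrable. Then $v\in[0,\infty]$ is a constant, and we must show that $v=2/(d+2)$.

\smallskip\noindent\textbf{The walk.}
Let $h_i$, $i\in\mathbb Z$, be independent random elements of the form $k\,g_1k'$, where $k,k'$ are independent uniform rotations. Choose $(S,P)$ according to $\hat\nu$, independently of the $h_i$. Define $S^0=S$ and $S^{i+1}=h_iS^i$ for all $i\in\mathbb Z$. As $\hat\nu$ is invariant, the process $(S^i,P,h_i)_{i\in\mathbb Z}$ is stationary.

The surface $S^i$ is a rotation of $S_{z_i}$, where $(z_i)$ is a two-sided isotropic random walk on $\D$ with unit steps and $z_0=0$. Let $t_n$ be the distance from $0$ to $z_n$. By Furstenberg's theorem~\cite{Furstenberg}, $t_n/n$ converges almost surely and in $L^1$ to a constant $\tau>0$, and $z_i$ converges to points $\xi_\pm\in\partial\D$ as $i\to\pm\infty$. Given $S,P,h_0,\dots,h_{n-1}$, the pair $(\xi_+,\xi_-)$ has the distribution $\omega_{z_n}\times\omega_0$, because the remaining steps are independent and isotropic. In particular $\xi_\pm$ are almost surely generic and distinct. Put $\rho=\rho(\xi_+,\xi_-)$.

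Fix $N\ge4$ and let $A_i=A(S^i,P)$. The frames $A_0$ and $A_n$ are determined by $S,P,h_0,\dots,h_{n-1}$. Hence Theorem~\ref{th:mean} gives
\begin{equation}
\label{eq:two:ways}
a_n:=\E\,L_\rho(A_0,A_n)=\E\,L_{\rho(z_n,0)}(A_0,A_n).
\end{equation}
We estimate the two expectations separately.

\smallskip\noindent\textbf{The quasi-Fuchsian side.}
Apply Proposition~\ref{pr:radius} with $z=z_n$. Given $(S,P)$, the distribution of $z_n$ is rotation invariant and compactly supported, so $U(z_n)$ has conditional mean zero. The two terms with $\psi$ have equal means by stationarity. Therefore
\[
\E\dist(o_-,o_+)=\frac2{d+2}\,\E\log\cosh t_n=\frac{2}{d+2}\,\tau n+o(n).
\]
By~\eqref{eq:displacement}, Proposition~\ref{pr:lengths} applies to $A_0,A_n$ and $o_-,o_+$ with
\[
R=C\big(1+B(S^0,P)+B(S^n,P)\big).
\]
The mean of $R$ is finite and independent of $n$. So every $a_n$ is finite, and all limit points of $a_n/(\tau n)$ lie in the interval
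\begin{equation}
\label{eq:first}
\Big[\Big(1-\frac2N\Big)\frac2{d+2}\,,\ \frac2{d+2}\Big].
\end{equation}

\smallskip\noindent\textbf{Uniform integrability.}
By~\eqref{eq:BF} there are points $o_i\in\HH$ which every element of $\rho(A_i)$ moves by at most
\[
R_i=C+\sum_{\gamma\in A_i\cup A_i^2}\ell_\rho(\gamma).
\]
The variables $R_i$ are identically distributed. They are integrable by Lemma~\ref{lm:frames} and Theorem~\ref{th:mean} with $z=w=0$. Apply the upper bound of Proposition~\ref{pr:lengths} to $A_0,A_n$, then the triangle inequality, and then the lower bound to each pair $A_i,A_{i+1}$. We get
\[
L_\rho(A_0,A_n)\le C\sum_{i=0}^{n-1}\big(L_\rho(A_i,A_{i+1})+R_i+R_{i+1}\big).
\]
The summands are identically distributed, and they are integrable since $a_1<\infty$. Hence the variables $L_\rho(A_0,A_n)/n$ are uniformly integrable.

\smallskip\noindent\textbf{The degenerate side.}
Project $z_i$ orthogonally to the geodesic from $\xi_-$ to $\xi_+$. Let $S^i_*$ be the flat surface over the projection, rotated so that $\cF_{\xi_+}$ is vertical and $\cF_{\xi_-}$ is horizontal. Then $\rho_{S_*^i}=\rho$, and $S^n_*=g_{T_n}S^0_*$ with $T_n\to+\infty$. The distances from the points $z_i$ to the geodesic are identically distributed, so $T_n/n\to\tau$ in probability.

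The surface $S^0_*$ is obtained from $S$ by an element of $\PSL$ which depends only on the $h_i$. Hence $(S^0_*,P)$ has distribution $\hat\nu$, and Lemma~\ref{lm:existence} applies to it. Let $o^*_i=o(S^i_*,P)$ be the points~\eqref{eq:o}. With the function $M$ of $(S^0_*,P)$ we obtain
\[
\frac{\dist(o_0^*,o_n^*)}{\tau n}=\frac1{\tau n}\left|\log\frac{M(1)}{M(e^{-T_n})}\right|\longrightarrow v\qquad\text{in probability.}
\]
The variables $\max_{\gamma\in A_i}|\gamma|_{o_i^*}$ are finite and identically distributed. So the error terms in Proposition~\ref{pr:lengths}, applied to $A_0,A_n$ and $o_0^*,o_n^*$, tend to zero in probability after division by $n$. By uniform integrability $v$ is finite, and all limit points of $a_n/(\tau n)$ lie in the interval
\begin{equation}
\label{eq:second}
\Big[\Big(1-\frac2N\Big)v\,,\ v\Big].
\end{equation}

Thus the intervals~\eqref{eq:first} and~\eqref{eq:second} intersect for every $N\ge4$. Letting $N\to\infty$ we get $v=2/(d+2)$.
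\end{proof}

\section{The mean value formula}
\label{sec:mean}

\begin{proof}[Proof of Theorem~\ref{th:mean}]
Let $\gamma\ne1$ and $u(z,w)=\ell_{\rho(z,w)}(\gamma)$. The element $\rho(z,w)(\gamma)$ is loxodromic. Its multiplier at the attracting fixed point is a nonvanishing holomorphic function of $(z,\bar w)$ with modulus $e^{-u}$. Hence $u$ is positive and harmonic in each variable. The inequality of Bers~\cite{Bers} gives
\begin{equation}
\label{eq:Bers}
u(z,w)\le2\,\ell_{X_w}(\gamma).
\end{equation}

Fix $w$. By~\eqref{eq:Bers} the function $u(\cdot,w)$ is bounded. By part (b) of the theorem in section~\ref{ss:manifold}, it has the limit $u(\xi,w)=\ell_{\rho(\xi,w)}(\gamma)$ at every generic $\xi$. Therefore
\begin{equation}
\label{eq:one}
u(z,w)=\int u(\xi,w)\,d\omega_z(\xi).
\end{equation}

Now fix a generic $\xi$. The function $u(\xi,\cdot)$ is a locally bounded limit of positive harmonic functions. So it is harmonic and nonnegative, and it is the Poisson integral of a finite measure $\mu_\xi$ on $\partial\D$. We show that $\mu_\xi$ has no singular part.

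By part (a) of the theorem in section~\ref{ss:manifold}, the function $u$ is bounded near $(\xi,\eta)$ for \textit{every} $\eta\in\partial\D$ different from $\xi$, generic or not. Hence $\mu_\xi$ has a locally bounded density on $\partial\D\setminus\{\xi\}$.

It remains to exclude an atom at $\xi$. An atom would force $u(\xi,s\xi)\ge c\,(1-s)^{-1}$ with $c>0$ as $s\to1$. On the other hand, $\ell_{X_w}(\gamma)^2$ is at most $4\pi(g-1)$ times the extremal length of $\gamma$ on $X_w$. This extremal length is at most $\frac{1+|w|}{1-|w|}$ times its value on $X$. By~\eqref{eq:Bers},
\[
u(\xi,w)=O\big((1-|w|)^{-1/2}\big),
\]
so there is no atom.

Thus $u(\xi,\cdot)$ is the Poisson integral of its radial limits. At a generic $\eta\ne\xi$ the limit is $\ell_{\rho(\xi,\eta)}(\gamma)$, again by part (b). Substituting this in~\eqref{eq:one} gives~\eqref{eq:mean}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:walk}]
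Let $\gamma_n$ be the position of the walk at time $n$, let $F$ be its support and let $h>0$ be its asymptotic entropy. For a discrete faithful $\rho$ let $\chi(\rho)=\lim|\gamma_n|_o/n$ be the drift. We use two known facts. The hitting measure on $\Chat$ has dimension $h/\chi(\rho)$, see~\cite{Tanaka}; and $\ell_\rho(\gamma_n)/n\to\chi(\rho)$ almost surely, see~\cite{AS}. For $\rho=\rho(\xi,\eta)$ the hitting measure is $(c_{\xi,\eta})_*\sigma$, by uniqueness of the stationary measure.

By~\eqref{eq:BF},
\[
\frac{\ell_\rho(\gamma_n)}n\le C+\sum_{\gamma\in F\cup F^2}\ell_\rho(\gamma).
\]
The right-hand side is integrable in $(\xi,\eta)$ by Theorem~\ref{th:mean}. Apply~\eqref{eq:mean} to $\gamma_n$ with $z=w=0$, divide by $n$ and use dominated convergence. We get $\iint\chi(\rho(\xi,\eta))\,d\omega_0\,d\omega_0=\chi(\rho(0,0))$. It remains to divide by $h$.
\end{proof}

\section{The conformal radius at a conical point}
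\label{sec:radius}

In this section we prove Proposition~\ref{pr:radius}. Put $k=d+2$.

\subsection{The two points}

Identify the universal cover of $X$ with the disc $\Delta=\{|u|<1\}$, so that $P$ lifts to $0$. Let $f_z$ be the quasiconformal homeomorphism of $\Chat$ with Beltrami coefficient $z\,\bar q/|q|$ on $\Delta$ and zero outside, normalized by
\[
f_z(0)=0,\qquad f_z(u)/u\to1\ \text{ as }u\to\infty .
\]
It conjugates the Fuchsian group to $\rho(z,0)$, and $f_z(u)$ is holomorphic in $z$ for every $u$, see~\cite{AB}. By Koebe's theorem the domain $\Omega=f_z(\Delta)$ lies in the disc of radius $4$.

Let $r(u)$ be the conformal radius of $\Omega$ at $u\in\Omega$, so that the hyperbolic metric of $\Omega$ is $2|du|/r(u)$. The area theorem gives $r(0)\le1$. In the upper half-space put
\[
o_-=(0,1),\qquad o_+=(0,r(0)),\qquad\text{so that}\quad\dist(o_-,o_+)=-\log r(0).
\]

We check~\eqref{eq:displacement}. The theorems of Koebe and Bieberbach give $\dist(u,\partial\Omega)\ge r(u)/4$ and $|\nabla r|\le4$. By the second inequality, the map $j(u)=(u,r(u))$ from $\Omega$ with its hyperbolic metric to $\HH$ is Lipschitz with an absolute constant.

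Let $G=\rho(z,0)(\gamma)$. Write $G=G_1\circ G_0$, where $G_1$ is the affine map tangent to $G$ at $0$, and $G_0(u)=u/(1-u/p)$ with $p=G^{-1}(\infty)$. Since $G$ preserves $\Omega$, we have $p\notin\Omega$, and so $|p|\ge r(0)/4$. Hence $G_0$ moves $o_+$ by at most an absolute constant. Also $r(G(0))=|G'(0)|\,r(0)$, which means that $G_1(o_+)=j(G(0))$. The hyperbolic distance in $\Omega$ from $0$ to $G(0)$ is $|\gamma|_{X_z}$. This proves the bound for $o_+$.

The bound for $o_-$ follows by the same argument, applied to the other component of the domain of discontinuity in the coordinate $1/u$. In that coordinate its conformal radius at the origin equals $1$.

\subsection{The distance between them}

Near $P$ choose a holomorphic coordinate $y$ with $q=y^d\,dy^2$, so that $\zeta=\frac2k\,y^{k/2}$. Define
\[
\psi(S,P)=\log\left|\frac{dy}{du}(0)\right| .
\]
This does not change when $S$ is rotated. The ratio $\bar\zeta/\zeta$ is single-valued near $P$, and
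\[
y_z=y\,\big(1+z\,\bar\zeta/\zeta\big)^{2/k}
\]
satisfies $\frac2k\,y_z^{k/2}=\zeta+z\bar\zeta$. So $y_z$ is a holomorphic coordinate on $X_z$ near $P$, and its value at each point is holomorphic in $z$. The flat coordinate of $S_z$ is $(\zeta+z\bar\zeta)\cosh t$. Hence the coordinate which plays the role of $y$ for $S_z$ is $(\cosh t)^{2/k}y_z$.

The map $f_z$ is univalent as a function of $y_z$, so
\[
D(z)=\frac{df_z}{dy_z}(P)=\lim_{u\to0}\frac{f_z(u)}{y_z(u)}
\]
does not vanish. Each quotient on the right is holomorphic in $z$. For $z$ in a compact set, $f_z$ is holomorphic and bounded by $4$ on a disc of fixed radius in the coordinate $y_z$. By the Schwarz lemma the quotients are locally uniformly bounded, and therefore $D$ is holomorphic.

The chain rule gives
\[
\log r(0)=\log|D(z)|-\frac2k\log\cosh t+\psi(S_z,P).
\]
At $z=0$ this reads $0=\log|D(0)|+\psi(S,P)$. Subtracting, we obtain~\eqref{eq:distance} with the harmonic function $U(z)=-\log|D(z)/D(0)|$.

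\subsection{Integrability}

Let $\varepsilon=\tanh(\sys X/4)$. The disc $|u|<\varepsilon$ embeds in $X$. On it $q=\phi(u)\,du^2$, and the coefficient of $u^d$ in $\phi$ has modulus $e^{k\psi}$. By Cauchy's estimate on circles,
\[
1\ge\int_{|u|<\varepsilon}|\phi|\ \ge\ \frac{2\pi}{k}\,e^{k\psi}\varepsilon^k .
\]
So $\psi$ is bounded above by an integrable function, by Lemma~\ref{lm:frames}.

Let $\delta$ be the flat distance in $\tilde S$ from $P$ to the nearest zero different from $P$. The disc $|y|<(k\delta/2)^{2/k}$ embeds in $\Delta$, so the Schwarz lemma gives
\[
\psi\ge\frac2k\log\frac{k\delta}2 .
\]
If $P$ is a zero, then $\delta\ge\lf(S)$. If $P$ is distributed according to the area, then $\delta<s$ has probability $O(s^2)$, uniformly in $S$. In both cases $\psi$ is bounded below by an integrable function. Proposition~\ref{pr:radius} is proved. \qed

\section{Distances and translation lengths}
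\label{sec:lengths}

In this section we prove Proposition~\ref{pr:lengths}. We identify an element $\gamma\in\Gamma$ with a matrix $\left(\begin{smallmatrix}\gamma_{11}&\gamma_{12}\\ \gamma_{21}&\gamma_{22}\end{smallmatrix}\right)$ of determinant one representing $\rho(\gamma)$.

\begin{Lemma}
\label{lm:triangular}
There is an absolute constant $C_1$ with the following property. Let $\alpha,\beta\in\Gamma$ be noncommuting elements whose entries have modulus at most $e^R$, where $R\ge1$. Then
\[
\max(|\alpha_{12}|,|\beta_{12}|)\ge e^{-C_1R}\qquad\text{and}\qquad\max(|\alpha_{21}|,|\beta_{21}|)\ge e^{-C_1R}.
\]
\end{Lemma}

\begin{proof}
Let $\kappa=[\alpha,\beta]\ne1$. The centralizer of $\kappa$ in $\Gamma$ is cyclic and malnormal, and it does not contain both $\alpha$ and $\beta$. So one of $\alpha\kappa\alpha^{-1}$ and $\beta\kappa\beta^{-1}$, call it $\kappa'$, does not commute with $\kappa$. The group generated by $\kappa$ and $\kappa'$ is discrete and nonelementary. J{\o}rgensen's inequality~\cite{Jorgensen} gives
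\[
|\tr^2\kappa-4|+|\tr[\kappa,\kappa']-2|\ge1 .
\]
Both expressions under the modulus signs are regular functions of $(\alpha,\beta)$ on $\operatorname{SL}(2,\mathbb C)^2$. They vanish when $\alpha_{12}=\beta_{12}=0$, since then $\kappa$ and $\kappa'$ are lower triangular and unipotent. Hence each has the form $\alpha_{12}Q_1+\beta_{12}Q_2$, with fixed polynomials $Q_1,Q_2$ in the entries. This gives the first inequality. The second is symmetric.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:lengths}]
Let $T=\dist(o,o')$. The upper bound follows from
\[
\ell_\rho(\alpha\alpha')\le|\alpha|_o+|\alpha'|_o\le2R+2T .
\]

For the lower bound put $o=(0,1)$ and $o'=(0,e^{-T})$. The displacement of a point on the vertical axis is given by
\[
2\cosh|\gamma|_{(0,s)}=|\gamma_{11}|^2+|\gamma_{22}|^2+s^{-2}|\gamma_{12}|^2+s^2|\gamma_{21}|^2 .
\]
So the entries of each $\alpha\in A$ have modulus at most $e^R$. For $\alpha'\in A'$ the same is true of $\alpha'_{11}$, $\alpha'_{22}$, $e^{T}\alpha'_{12}$ and $e^{-T}\alpha'_{21}$. Apply Lemma~\ref{lm:triangular} to pairs from $A$ and, after a diagonal conjugation, to pairs from $A'$. We find that
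\[
|\alpha_{12}|\ge e^{-C_1R}\qquad\text{and}\qquad|\alpha'_{21}|\ge e^{T-C_1R}
\]
for all but at most one $\alpha\in A$ and all but at most one $\alpha'\in A'$. For these pairs
\[
2e^{\ell_\rho(\alpha\alpha')/2}\ge|\tr(\alpha\alpha')|\ge|\alpha_{12}\alpha'_{21}|-3e^{2R}\ge e^{T-2C_1R}-3e^{2R},
\]
and hence $\ell_\rho(\alpha\alpha')\ge2T-CR$. These pairs form a proportion at least $1-2/N$ of all pairs, and the remaining lengths are nonnegative.
\end{proof}

\section{Double limits for surfaces of infinite type}
\label{sec:infinite}

\begin{proof}[Proof of Theorem~\ref{th:infinite}]
Lift the representations $\rho(z,w)$ continuously to $\operatorname{SL}(2,\mathbb C)$. Parabolic elements of $\Gamma$ have constant trace. For a hyperbolic $\gamma$ let $\lambda_\gamma(z,w)$ be the branch of the complex translation length which equals $\ell_X(\gamma)$ at the origin. It is holomorphic in $(z,\bar w)$ and has positive real part. So the functions
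\[
\frac1{1+\lambda_\gamma}\qquad\text{and}\qquad1-e^{-\lambda_\gamma}
\]
are bounded and do not vanish.

Apply the theorems of Fatou and Riesz on the complex lines through the origin in the coordinates $(z,\bar w)$, and then Fubini's theorem. Both functions have nonzero radial limits at almost every $(\xi,\eta)$. The group $\Gamma$ is countable. Hence for almost every $(\xi,\eta)$ all traces have finite limits along $(s\xi,s\eta)$, and the limits for hyperbolic elements differ from $\pm2$.

Choose $\alpha,\beta\in\Gamma$ with hyperbolic commutator. The limit of $\tr[\alpha,\beta]$ is not $2$, so after conjugation the images of $\alpha$ and $\beta$ converge to an irreducible pair. The limits of $1,\alpha,\beta,\alpha\beta$ then form a basis of the matrix algebra. The traces of the products of any $\gamma$ with these four elements converge, so the image of $\gamma$ converges.

By the theorems of J{\o}rgensen~\cite{Jorgensen}, the limit is discrete and faithful on every finitely generated non-Abelian subgroup, and a nonelementary group is discrete as soon as all its two-generator subgroups are. So the limit is discrete and faithful. It has no accidental parabolics by the condition on the traces.

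For $s<1$ the mean of $\ell_{\rho(s\xi,s\eta)}(\gamma)$ over $(\xi,\eta)$ equals $\ell_X(\gamma)$, by harmonicity. The last assertion follows from Fatou's lemma.
\end{proof}

\end{document}
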